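# A de Finetti Theorem for Fermions and the Accuracy of Hartree–Fock–Bogolubov Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the approximation of arbitrary fermionic states by quasi-free states. We show that every $N$-fermion state has the same 1-body density matrix as a mixture of quasi-free states, and the same 2-body density matrix up to an error $C\sqrt N$ in Hilbert–Schmidt norm. The mixture can be chosen with no loss of entropy on average. No symmetry is assumed, $C$ is universal, and the order $\sqrt N$ is optimal.

It follows that Hartree–Fock–Bogolubov theory gives the free energy of any system with pair interaction $W$ to within $C\sqrt N\|W\|_{\mathrm{HS}}$, at every temperature. We also show that quasi-free states attain a fraction $cn^{-1/2}$ of the norm of every traceless quartic Hamiltonian in $n$ Majorana operators, which is again optimal.

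The proof is built on the anticommutator estimate for cubic operators from Christiansen's work on the correlation energy [1].

## 1 Introduction

A system of fermions with pair interactions is described by a Hamiltonian
$$H=Q+\frac12\sum_{p,q,r,s}W_{pq,rs}\,c_p^*c_q^*c_sc_r \tag{1.1}$$
on Fock space, where $Q$ is quadratic in the creation and annihilation operators. Its standard mean-field description is Hartree–Fock–Bogolubov (HFB) theory [2], in which the free energy is minimized over quasi-free states only. Hartree–Fock theory and BCS theory are special cases.

For bosons, mean-field theory is explained by a fact that does not involve the Hamiltonian. By the quantum de Finetti theorem, the low-order density matrices of *any* state of many bosons are close to those of a mixture of product states [3, 4]. It is natural to ask whether fermionic states have a similar structure, with quasi-free states in place of product states.

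The answers known to us all need further assumptions or address a coarser question. The fermionic de Finetti theorems of [5, 6] require invariance under permutations of the modes, and that of [7] describes semiclassical phase space distributions. The correlation inequalities of Bach [8] and Graf–Solovej [9], and the work on the correlation energy in [1, 10, 11], rely on the particular form of the interaction. The approximating Hamiltonian method [12, 13] treats interactions built from squares of macroscopic observables.

For general states, the closest result is due to Christiansen [14]. With the normalization $\operatorname{tr}\gamma_2=N(N-1)$, he proved that
$$\|\gamma_2\|_{\mathrm{HS}}\le\sqrt5\,N,\qquad \|\gamma_2-(1-\mathrm{Ex})\gamma_1\otimes\gamma_1\|_{\mathrm{HS}}\le\sqrt{5N\operatorname{tr}\gamma_1(1-\gamma_1)}, \tag{1.2}$$
where $\mathrm{Ex}$ exchanges the two tensor factors. The second bound is $o(N)$ only for states whose $\gamma_1$ is already close to a projection. We will show that the factor $\sqrt N$ disappears when mixtures of quasi-free states are allowed. The error is then $O(\sqrt N)$ for all states.

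### 1.1 Main Results

Let $\mathfrak h$ be a separable Hilbert space. A state $\omega$ is given by a density matrix $\rho$ on the fermionic Fock space over $\mathfrak h$, and its entropy is $S(\omega)=-\operatorname{tr}\rho\log\rho$. Its 1- and 2-body density matrices have the entries
$$(\gamma_1^\omega)_{r,p}=\omega(c_p^*c_r),\qquad (\gamma_2^\omega)_{rs,pq}=\omega(c_p^*c_q^*c_sc_r).$$
A state is *quasi-free* if it is even and obeys Wick's rule, with pairing allowed. The letters $C$ and $c$ always denote positive universal constants.

Our main result is the following.

**Theorem 1.1.** *Let $\omega$ be a pure or mixed $N$-particle state. Then there are finitely many quasi-free states $\omega_j$ and probability weights $p_j$ such that*
$$\sum_jp_j\gamma_1^{\omega_j}=\gamma_1^\omega,\qquad \sum_jp_jS(\omega_j)\ge S(\omega)$$
*and*
$$\Big\|\gamma_2^\omega-\sum_jp_j\gamma_2^{\omega_j}\Big\|_{\mathrm{HS}}\le C\sqrt{\operatorname{tr}\gamma_1^\omega(1-\gamma_1^\omega)}\le C\sqrt N .$$

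For comparison, $\|\gamma_2\|_{\mathrm{HS}}$ is of order $N$ both for Slater determinants and for Yang's pairing states [15]. The latter also show that pairing must be allowed: their $\gamma_2$ has an eigenvalue of order $N$, whereas $\gamma_2\le2$ for any mixture of Slater determinants.

For the corresponding statement about energies, let $T\ge0$. Let $F_T$ be the minimum of $\omega(H)-TS(\omega)$ over all states, and $F_T^{\mathrm{HFB}}$ the minimum over quasi-free states.

**Theorem 1.2.** *Let $\mathfrak h$ have any finite dimension, and let $H$ be given by (1.1) with $Q$ and $W$ self-adjoint. Then for all $T\geq0$*
$$0\le F_T^{\mathrm{HFB}}-F_T\le C\|W\|_{\mathrm{HS}}\sqrt{\operatorname{tr}\gamma_1(1-\gamma_1)}\le C\|W\|_{\mathrm{HS}}\sqrt N,$$
*where $\gamma_1$ belongs to the Gibbs state (to any ground state if $T=0$) and $N=\operatorname{tr}\gamma_1$.*

There is no condition on $Q$ or on the sign of $W$. The order $\sqrt N$ is optimal in both theorems, as we show in Section 5.

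As an example, consider a lattice $\Lambda\subset\mathbb Z^d$ with arbitrary hopping and disorder. Let the interaction be $\sum_{x,y}\ell^{-d}w((x-y)/\ell)\,O_x^*O_y$, where $w$ is real, even, bounded and compactly supported, and $O_x$ is an on-site density, spin or pair operator. Then $\|W\|^2_{\mathrm{HS}}=O(|\Lambda|\ell^{-d})$. The HFB free energy per site is therefore correct up to $O(\ell^{-d/2})$, uniformly in the volume and the temperature. On the other hand, the theorem gives nothing for interactions that are not Hilbert–Schmidt, such as the Coulomb potential without a cut-off.

Theorem 1.1 also controls the spectrum of $\gamma_2$.

**Corollary 1.3.** *The eigenvalues $\lambda_1\ge\lambda_2\ge\dots$ of the 2-body density matrix of an $N$-particle state obey*
$$\sum_{k=1}^M\lambda_k\le N+2M+C\sqrt{MN},\qquad M\ge1 .$$

Yang [15] proved that $\lambda_1\le N$, and (1.2) bounds the sum by $\sqrt{5M}\,N$. The corollary shows that Yang's bound holds asymptotically for the *sum* of any $o(N)$ eigenvalues. Fragmenting a pair condensate can therefore not increase its total size beyond $N+o(N)$.

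Our last result concerns multiplicative approximation. Bravyi, Gosset, König and Temme [16] showed that quasi-free states attain a fraction of order $(n\log n)^{-1}$ of the largest eigenvalue of any traceless quartic Hamiltonian in $n$ Majorana operators. For the Sachdev–Ye–Kitaev model they attain only $O(n^{-1/2})$ of either end of the spectrum [17, 18, 19]. We close this gap for the operator norm.

**Theorem 1.4.** *Let $H$ be a traceless self-adjoint sum of quadratic and quartic terms in $n$ Majorana operators. Then there is a quasi-free state $\omega$ with*
$$|\omega(H)|\ge c\,n^{-1/2}\|H\|_{\mathrm{Op}}.$$

This is an existence statement about the larger end of the spectrum in absolute value. We do not determine the optimal ratio for a prescribed end.

### 1.2 Outline of the Paper

In Section 2 we pass to Majorana operators and state the inequality, Theorem 2.1, from which all the results follow. Proving it amounts to controlling the fourth cumulant $K$ of a suitable state.

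In Section 3 we use the key idea of [1, Section 5.1], also found in [10, 14]: a cubic fermionic operator is controlled by its anticommutator with its adjoint, which has degree four rather than six. The same cancellation underlies Erdahl's representability conditions [20] and the certificates of Hastings and O'Donnell [17]. In [1] the quartic terms are bounded by a number operator. We keep them, and identify them as variances of quadratic operators. It follows that $K$ can be large only if certain quadratic operators, built from $K$ itself, fluctuate strongly.

In Section 4 we exclude such fluctuations by adding a concave penalty to the free energy. This step is in the spirit of the approximating Hamiltonian method [12], of the double commutator bounds in [21], and of the decompositions used for spin systems in [22, 23]. The paper [23] includes an analogue of Theorem 1.2 for the classical Ising model.

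In Section 5 we deduce Theorems 1.1 and 1.2 and Corollary 1.3. Theorem 1.4 is proved in Section 6.

## 2 Reformulation in Terms of Majorana Operators

Until Section 5 we take $\mathfrak h=\mathbb C^m$ and $n=2m$. Define self-adjoint operators $\phi_1,\dots,\phi_n$ by $c_p=\frac12(\phi_{2p-1}+i\phi_{2p})$, so that $\{\phi_i,\phi_j\}=2\delta_{ij}$. For a state $\omega$ we set
$$G_{ij}=\omega(\phi_i\phi_j)=\delta_{ij}+\Gamma_{ij},\qquad \nu(\omega)=\operatorname{tr}(1-\Gamma^2).$$
The matrix $\Gamma$ is Hermitian and antisymmetric, hence purely imaginary, and $-1\le\Gamma\le1$.

We consider Hamiltonians
$$H=Q+H_J,\qquad H_J=\sum_{i,j,k,l}J_{ijkl}\,\phi_i\phi_j\phi_k\phi_l, \tag{2.1}$$
where $J$ is real and totally antisymmetric, and $Q$ is a self-adjoint quadratic operator plus a constant. For vectors, matrices and tensors, $\|\cdot\|$ denotes the $\ell^2$ norm over all indices and $\langle\cdot,\cdot\rangle$ the corresponding inner product.

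**Theorem 2.1.** *For every $H$ of the form (2.1), every $T\ge0$ and every state $\omega$,*
$$\omega(H)-TS(\omega)\ge F_T^{\mathrm{HFB}}-C_0\|J\|\sqrt{\nu(\omega)},$$
*where $C_0$ is a universal constant.*

### 2.1 Notation and Basic Identities

We write $\phi(f)=\sum_if_i\phi_i$ for $f\in\mathbb C^n$, and $e_1,\dots,e_n$ for the standard basis. Then
$$\omega(\phi(f)^*\phi(g))=\langle f,(1+\Gamma)g\rangle. \tag{2.2}$$
We use two standard facts about quasi-free states (see [2]). Every Hermitian antisymmetric $\Gamma$ with $-1\le\Gamma\le1$ belongs to a unique quasi-free state $\omega_\Gamma$. Moreover, $\omega_\Gamma$ has the largest entropy among all states with this $\Gamma$.

The *cumulant* of $\omega$ is the tensor
$$K_{ijkl}=\omega(\phi_i\phi_j\phi_k\phi_l)-G_{ij}G_{kl}+G_{ik}G_{jl}-G_{il}G_{jk}.$$
By the anticommutation relations it is totally antisymmetric and real. With the notation $J(A,B)=\sum J_{ijkl}A_{ij}B_{kl}$ we have
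$$\omega(H_J)=3J(\Gamma,\Gamma)+\langle J,K\rangle,\qquad \omega(H)=\omega_\Gamma(H)+\langle J,K\rangle. \tag{2.3}$$
We also regard $K$ as a real symmetric operator on $\mathbb C^n\otimes\mathbb C^n$, acting by $(KA)_{ij}=\sum_{k,l}K_{ijkl}A_{kl}$. Products such as $K^2$ are meant in this sense.

On operators on Fock space we use the positive semidefinite form
$$(X,Y)=\tfrac12\,\omega(X^*Y+YX^*),\qquad \|X\|_\omega^2=(X,X).$$
It satisfies $(\phi(f),\phi(g))=\langle f,g\rangle$.

For antisymmetric $A$, let $q(A)=\sum_{i,j}A_{ij}q_{ij}$ with $q_{ij}=\phi_i\phi_j-G_{ij}$. Since $q_{ij}^*=-q_{ij}$,
$$(q_{ij},q_{kl})=-\operatorname{Re}\omega(q_{ij}q_{kl})=\operatorname{Re}(G_{ik}G_{jl}-G_{il}G_{jk})-K_{ijkl}.$$
Hence, for antisymmetric $A$ and $B$,
$$(q(A),q(B))=\langle A,VB\rangle,\qquad V=2(1+\Gamma\otimes\Gamma)-K,\qquad 0\le V+K\le4. \tag{2.4}$$
Finally, we record the commutator
$$[q(A),\phi(f)]=4\phi(Af). \tag{2.5}$$

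## 3 A Cubic Estimate for the Cumulant

In this section $\omega$ is an arbitrary state. For $f\in\mathbb C^n$ let $K_f$ be the 3-tensor $(K_f)_{ijk}=\sum_lf_lK_{lijk}$. We define two seminorms on $\mathbb C^n$ by
$$\kappa(f)^2=\|K_f\|^2=\sum_i\|K(f\otimes e_i)\|^2,\qquad u(f)^2=\kappa(f)^2+\sum_i\|K^2(f\otimes e_i)\|^2 .$$
Both are unchanged when $f$ is replaced by $\bar f$. We have $\kappa(f)^2=\langle f,Rf\rangle$ for the real symmetric matrix
$$R_{ll'}=\sum_{i,j,k}K_{lijk}K_{l'ijk}.$$
For every orthonormal basis $(f_p)$,
$$\sum_p\kappa(f_p)^2=\|K\|^2,\qquad \sum_pu(f_p)^2=U^2,\qquad\text{where } U^2:=\|K\|^2+\|K^2\|^2. \tag{3.1}$$

The main result of this section is the following.

**Proposition 3.1.** *For all $f\in\mathbb C^n$,*
$$\kappa(f)^3\le52\,\langle f,(1+\Gamma)f\rangle\,u(f). \tag{3.2}$$
*Furthermore,*
$$(\operatorname{tr}R^3)^{1/2}\le52\,U,\qquad \|K\|^3\le52\,\nu(\omega)\,U. \tag{3.3}$$

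### 3.1 Wick-Ordered Cubic Operators

For a totally antisymmetric complex 3-tensor $t$ we define
$$\tau(t)=\sum_{i,j,k}t_{ijk}\big(\phi_i\phi_j\phi_k-3\Gamma_{jk}\phi_i\big),$$
and we write $t_i$ for the matrix $(t_{ijk})_{j,k}$.

**Lemma 3.2.** *For all such $t$ and all $f\in\mathbb C^n$,*
$$(\tau(t),\phi(f))=0,\qquad \omega(\tau(t)^*\phi(f))=\langle t,K_f\rangle, \tag{3.4}$$
*and*
$$\{\tau(t)^*,\tau(t)\}=9\sum_i\{q(t_i)^*,q(t_i)\}-24\|t\|^2. \tag{3.5}$$

**Proof:** Put $\theta=\sum t_{ijk}\phi_i\phi_j\phi_k$, $B_i=\sum_{j,k}t_{ijk}\phi_j\phi_k$ and $b_i=\omega(B_i)$. Then
$$\tau(t)=\theta-3\phi(b),\qquad q(t_i)=B_i-b_i,\qquad \{\phi_i,\theta\}=6B_i.$$
Thus $\{\phi_i,\tau(t)\}=6q(t_i)$. This has expectation zero, which proves the first identity.

By the definition of $K$ and the antisymmetry of $t$,
$$\omega(\phi_l\theta)=\sum_{i,j,k}t_{ijk}K_{lijk}+3\sum_iG_{li}b_i.$$
The last term equals $3\,\omega(\phi_l\phi(b))$. Subtracting it and taking complex conjugates proves the second identity.

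For (3.5), recall that two monomials of degrees $d$ and $d'$ with $r$ common indices commute up to the sign $(-1)^{dd'-r}$. Consequently both $\{\theta^*,\theta\}$ and $\sum_i\{B_i^*,B_i\}$ consist of a quartic part and a constant.

The quartic part of $\{\theta^*,\theta\}$ comes from pairs of monomials with one common index. This index can stand in $3\cdot3$ positions, so the quartic part is $9$ times that of $\sum_i\{B_i^*,B_i\}$. The constants are the normalized traces, which are $12\|t\|^2$ and $4\|t\|^2$ respectively. Therefore
$$\{\theta^*,\theta\}=9\sum_i\{B_i^*,B_i\}-24\|t\|^2.$$
Replacing $\theta$ by $\theta-3\phi(b)$ adds
$$-18\sum_i(\bar b_iB_i+b_iB_i^*)+18\|b\|^2$$
to the left side. Replacing $B_i$ by $B_i-b_i$ adds the same expression to the right side. $\square$

### 3.2 Conclusion of Proposition 3.1

Take $t=K_f$, so that $t_i=K(f\otimes e_i)$. By (3.5), (2.4) and the Cauchy–Schwarz inequality,
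$$\|\tau(K_f)\|_\omega^2=9\sum_i\langle t_i,Vt_i\rangle-12\|t\|^2\le24\|t\|^2+9\|t\|\Big(\sum_i\|Kt_i\|^2\Big)^{1/2}\le26\,\kappa(f)u(f). \tag{3.6}$$
Since $\omega(X^*X)\le2\|X\|_\omega^2$, equations (3.4) and (2.2) give
$$\kappa(f)^4=|\omega(\tau(K_f)^*\phi(f))|^2\le52\,\kappa(f)u(f)\,\langle f,(1+\Gamma)f\rangle.$$
This is (3.2).

For a real unit vector $f$ we have $\langle f,(1+\Gamma)f\rangle=1$. Squaring (3.2) and summing over a real eigenbasis of $R$ therefore proves the first bound in (3.3).

For the second bound, let $(f_p)$ be an orthonormal eigenbasis of $\Gamma$, with eigenvalues $\sigma_p$. Then $\Gamma\bar f_p=-\sigma_p\bar f_p$. Applying (3.2) to $f_p$ or to $\bar f_p$, according to the sign of $\sigma_p$, we get
$$\kappa(f_p)^3\le52(1-|\sigma_p|)\,u(f_p)\le52(1-\sigma_p^2)\,u(f_p).$$
By Hölder's inequality and (3.1),
$$\|K\|^2\le52^{2/3}\Big(\sum_p(1-\sigma_p^2)\Big)^{2/3}\Big(\sum_pu(f_p)^2\Big)^{1/3}=\big(52\,\nu(\omega)\,U\big)^{2/3}.\qquad\square$$

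## 4 Analysis of the Penalized Free Energy

By (3.3), a state with $U\le C\|K\|$ satisfies $\|K\|\le C\sqrt\nu$. We now show that minimizers of a penalized free energy have this property unless $K$ is already small.

**Proposition 4.1.** *Let $T,\eta>0$, and let $\omega$ minimize*
$$\mathcal E(\omega)=\omega(H)-TS(\omega)+\eta\,\nu(\omega)$$
*over all states. Then its cumulant obeys*
$$\|K\|\le C\big(\sqrt{\nu(\omega)}+\eta^{-1}\|J\|\big).$$

A minimizer exists by compactness. Throughout this section $\omega$ is a fixed minimizer, $\rho$ is its density matrix, and the notation of Sections 2 and 3 refers to it.

### 4.1 The Second Variation

Define the self-adjoint operator
$$\tilde H=H-2\eta\sum_{i,j}\overline{\Gamma_{ij}}\,\phi_i\phi_j.$$
Let $\omega'$ be any state, with matrix $\Gamma'$. Since $\nu=n-\|\Gamma\|^2$, the inequality $\mathcal E(\omega')\ge\mathcal E(\omega)$ reads
$$\big(\omega'(\tilde H)-TS(\omega')\big)-\big(\omega(\tilde H)-TS(\omega)\big)\ge\eta\|\Gamma'-\Gamma\|^2. \tag{4.1}$$
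In particular $\omega$ is the Gibbs state of $\tilde H$ at temperature $T$. The left side of (4.1) is then $T$ times the relative entropy $S(\omega'|\omega)$.

Let $\mathcal L=[\tilde H,\,\cdot\,]$ and $\vartheta(x)=\tanh(x/2T)$. In an eigenbasis of $\tilde H$, with eigenvalues $E_\alpha$ and Gibbs weights $\rho_\alpha>0$, we have
$$(X,Y)=\sum_{\alpha,\beta}\frac{\rho_\alpha+\rho_\beta}2\,\overline{X_{\alpha\beta}}\,Y_{\alpha\beta},\qquad (\mathcal LY)_{\alpha\beta}=(E_\alpha-E_\beta)Y_{\alpha\beta}.$$
So $\mathcal L$ is self-adjoint with respect to $(\cdot,\cdot)$. Since $\rho_\beta-\rho_\alpha=(\rho_\alpha+\rho_\beta)\,\vartheta(E_\alpha-E_\beta)$, we also have
$$\omega(X^*Y)=\big(X,(1+\vartheta(\mathcal L))Y\big). \tag{4.2}$$

For a real antisymmetric matrix $A$ we define the rotated states
$$\omega_s^A(X)=\omega\big(e^{-sq(A)/4}Xe^{sq(A)/4}\big),\qquad D(A)=\frac{d^2}{ds^2}\,\omega_s^A(\tilde H)\Big|_{s=0}.$$
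By (2.5), the tensors $\Gamma$ and $K$ of $\omega_s^A$ arise from those of $\omega$ by applying $e^{sA}$ to every index.

**Lemma 4.2.** *For every real antisymmetric $A$,*
$$\eta\|VA\|^2\le\frac T2\langle A,VA\rangle+2D(A).$$

**Proof:** The operator $X=iq(A)$ is self-adjoint and $\omega(X)=0$. Hence $\rho'=\rho+\frac\delta2\{\rho,X\}$ is a density matrix for small real $\delta$. By (2.4), the corresponding state $\omega'$ has $\|\Gamma'-\Gamma\|=|\delta|\,\|VA\|$.

Expanding the relative entropy to second order gives
$$S(\omega'|\omega)=\frac12\sum_{\alpha,\beta}|(\rho'-\rho)_{\alpha\beta}|^2\,\frac{\log\rho_\alpha-\log\rho_\beta}{\rho_\alpha-\rho_\beta}+O(\delta^3)=\frac{\delta^2}2\Big(X,\frac{\mathcal L}{2T}\coth\Big(\frac{\mathcal L}{2T}\Big)X\Big)+O(\delta^3),$$
where removable singularities are filled in by continuity. Now $y\coth y-y\tanh y=2y/\sinh(2y)\le1$. Inserting this in (4.1) and letting $\delta\to0$, we find
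$$\eta\|VA\|^2\le\frac T2(X,X)+\frac14\big(X,\mathcal L\vartheta(\mathcal L)X\big).$$
The claim follows because $(X,X)=\langle A,VA\rangle$ and
$$2\big(X,\mathcal L\vartheta(\mathcal L)X\big)=\omega\big([X,[\tilde H,X]]\big)=16D(A).\qquad\square$$

### 4.2 Estimates for the Mean-Field Modes

We decompose $\tilde H$ as
$$\tilde H=\mathrm{const}+\frac14\sum_{i,j}h_{ij}\phi_i\phi_j+H_J',\qquad H_J'=H_J-6\sum_{i,j,k,l}J_{ijkl}\Gamma_{kl}\,\phi_i\phi_j. \tag{4.3}$$
This defines a Hermitian antisymmetric matrix $h$, the mean-field Hamiltonian. Let $(f_p)_{p=1}^n$ be an orthonormal eigenbasis of $h$, with eigenvalues $\varepsilon_p$.

Since $Q$ is arbitrary, we have no bound on the $\varepsilon_p$. The next lemma shows that none is needed, because modes of high energy carry little of the cumulant.

**Lemma 4.3.** *The following bounds hold:*
$$\sum_p(T+|\varepsilon_p|)\,\kappa(f_p)^2\le C\|J\|U,\qquad \sum_p|\varepsilon_p|\,\kappa(f_p)\,\kappa(\Gamma f_p)\le C\|J\|U.$$

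**Proof:** Define $J_f$ in the same way as $K_f$, and put $j_p=\|J_{f_p}\|$. Then $\sum_pj_p^2=\|J\|^2$.

From $[H_J,\phi_l]=8\sum_{i,j,k}J_{ijkl}\phi_i\phi_j\phi_k$ and (2.5) we get $[H_J',\phi(f)]=-8\tau(J_f)$. Hence
$$(\mathcal L-\varepsilon_p)\phi(f_p)=-8\tau(J_{f_p}). \tag{4.4}$$
Consider the operator
$$v_p=\big(\vartheta(\mathcal L)-\vartheta(\varepsilon_p)\big)\phi(f_p).$$
By (4.2) and the two identities in (3.4),
$$(\tau(t),v_p)=\langle t,K_{f_p}\rangle\qquad\text{for all antisymmetric }t. \tag{4.5}$$

For real $x\ne\varepsilon$ we claim that
$$0\le\frac{\vartheta(x)-\vartheta(\varepsilon)}{x-\varepsilon}\le\frac5{T+|\varepsilon|}.$$
Indeed, the quotient is always at most $1/(2T)$. If $|x-\varepsilon|\ge|\varepsilon|/2$, it is at most $4/|\varepsilon|$. Otherwise it is at most $\vartheta'(|\varepsilon|/2)\le2/|\varepsilon|$, by concavity of $\vartheta$ on $[0,\infty)$.

The spectral theorem for $\mathcal L$, together with (4.4) and (4.5), now gives
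$$(T+|\varepsilon_p|)\|v_p\|_\omega^2\le5\big((\mathcal L-\varepsilon_p)\phi(f_p),v_p\big)\le40\,j_p\,\kappa(f_p). \tag{4.6}$$
On the other hand, (4.5) with $t=K_{f_p}$ and (3.6) imply
$$\kappa(f_p)^3\le26\,\|v_p\|_\omega^2\,u(f_p).$$
Combining the last two inequalities yields
$$(T+|\varepsilon_p|)\,\kappa(f_p)^2\le Cj_p\,u(f_p). \tag{4.7}$$
The first claim follows by summation, the Cauchy–Schwarz inequality and (3.1).

For the second claim let $g_p=(\Gamma-\vartheta(\varepsilon_p))f_p$. By (2.2) and (4.2) we have $\langle g,g_p\rangle=(\phi(g),v_p)$ for all $g$, so $\|g_p\|\le\|v_p\|_\omega$. Applying (3.2) to $g_p$ and then using (4.6), we obtain
$$|\varepsilon_p|\,\kappa(g_p)^3\le104\,|\varepsilon_p|\,\|v_p\|_\omega^2\,u(g_p)\le Cj_p\,\kappa(f_p)\,u(g_p).$$
If $\kappa(g_p)>\kappa(f_p)$, this gives $|\varepsilon_p|\kappa(g_p)^2\le Cj_pu(g_p)$. If not, (4.7) bounds $|\varepsilon_p|\kappa(g_p)^2$ directly.

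Since $\kappa(\Gamma f_p)\le\kappa(f_p)+\kappa(g_p)$ and $u(g_p)\le u(f_p)+u(\Gamma f_p)$, in both cases
$$|\varepsilon_p|\,\kappa(f_p)\,\kappa(\Gamma f_p)\le Cj_p\big(u(f_p)+u(\Gamma f_p)\big).$$
Finally $\sum_pu(\Gamma f_p)^2\le U^2$, because $\Gamma^2\le1$. Summing over $p$ completes the proof. $\square$

### 4.3 Estimation of the Double Commutators

We will apply Lemma 4.2 to the slices of the cumulant itself. These are the real antisymmetric matrices $A^{ab}=K(e_a\otimes e_b)$, with entries $A^{ab}_{ij}=K_{abij}$. They satisfy
$$\sum_{a,b}(A^{ab})^TA^{ab}=-\sum_{a,b}(A^{ab})^2=R,\qquad \sum_{a,b}A^{ab}_{ij}A^{ab}_{kl}=(K^2)_{ijkl}. \tag{4.8}$$

**Lemma 4.4.** *We have $\ \sum_{a,b}D(A^{ab})\le C\|J\|U$.*

**Proof:** By (2.3) and (4.3), every state $\omega'$ satisfies
$$\omega'(\tilde H)=\mathrm{const}-\tfrac14\operatorname{tr}(h\Gamma')+3J(\Gamma'-\Gamma,\Gamma'-\Gamma)+\langle J,K'\rangle.$$
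Take $\omega'=\omega_s^A$, differentiate twice at $s=0$, and sum over $A=A^{ab}$. Using (4.8) and the antisymmetry of $J$ and $K$, we find $\sum_AD(A)=I_1+I_2+I_3$, where
$$I_1=\frac14\operatorname{tr}h\Big(R\Gamma+\Gamma R-2\sum_AA^T\Gamma A\Big),\qquad I_2=6\sum_AJ([A,\Gamma],[A,\Gamma]),$$
$$I_3=-4\big\langle J,(R\otimes1\otimes1\otimes1)K\big\rangle+12\langle J,Y\rangle,\qquad Y=\sum_A(A\otimes A\otimes1\otimes1)K.$$

*The term $I_1$.* We have $\pm\sum_AA^T\Gamma A\le R$ and $|\langle f,R\Gamma f\rangle|\le\kappa(f)\kappa(\Gamma f)$. Evaluating the trace in the basis $(f_p)$ and using Lemma 4.3 gives
$$|I_1|\le\frac12\sum_p|\varepsilon_p|\big(\kappa(f_p)\kappa(\Gamma f_p)+\kappa(f_p)^2\big)\le C\|J\|U.$$

*The term $I_2$.* The map $A\mapsto[A,\Gamma]$ has norm at most $2$ with respect to $\|\cdot\|$. By (4.8), the 4-tensor $\sum_A[A,\Gamma]_{ij}[A,\Gamma]_{kl}$ is the image of $K^2$ under the tensor square of this map. Hence
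$$|I_2|\le24\|J\|\,\|K^2\|\le24\|J\|U.$$

*The term $I_3$.* We have $\|(R\otimes1\otimes1\otimes1)K\|^2=\operatorname{tr}R^3$. By (3.3) it therefore suffices to show that
$$\|Y\|^2\le2\operatorname{tr}R^3. \tag{4.9}$$
This inequality is invariant under orthogonal changes of basis, so we may assume that $R=\operatorname{diag}(r_1,\dots,r_n)$. The 3-tensors obtained from $K$ by setting one fixed index equal to $i=1,\dots,n$ are then mutually orthogonal, with squared norms $r_i$. Write
$$Y_{ijkl}=\sum_{a,b,x}K_{abix}\,Z^{jkl}_{abx},\qquad Z^{jkl}_{abx}=\sum_yK_{abjy}K_{xykl}.$$
By Bessel's inequality and by orthogonality, respectively,
$$\sum_{i:\,r_i\le r_j}Y_{ijkl}^2\le r_j\sum_{a,b,x}\big(Z^{jkl}_{abx}\big)^2,\qquad \sum_{x,k,l}\big(Z^{jkl}_{abx}\big)^2=\sum_yr_yK_{abjy}^2.$$
Since $Y$ is antisymmetric in $i$ and $j$, it follows that
$$\|Y\|^2\le2\sum_{a,b,j,y}r_jr_yK_{abjy}^2\le\sum_{a,b,j,y}(r_j^2+r_y^2)K_{abjy}^2=2\sum_jr_j^3.$$
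This proves (4.9). $\square$

### 4.4 Conclusion of Proposition 4.1 and Theorem 2.1

**Proof of Proposition 4.1:** We may assume that $K\ne0$. Set $\zeta=\|J\|/(\eta\|K\|)$. Summing Lemma 4.2 over the matrices $A^{ab}$ and using Lemma 4.4, we get
$$\eta\|VK\|^2\le\frac T2\|K\|\,\|VK\|+C\|J\|U.$$
Lemma 4.3 and (3.1) show that $T\|K\|^2\le C\|J\|U$. Together with $\|K\|\le U$, this gives
$$\|VK\|\le\frac{T\|K\|}{2\eta}+\sqrt{\frac{C\|J\|U}\eta}\le C\big(\zeta+\sqrt\zeta\big)U.$$
By (2.4) we have $\|K^2\|\le4\|K\|+\|VK\|$. Therefore
$$U\le5\|K\|+C\big(\zeta+\sqrt\zeta\big)U.$$
Hence there is a universal $\zeta_0>0$ such that $\zeta\le\zeta_0$ implies $U\le10\|K\|$. In that case (3.3) gives $\|K\|^2\le520\,\nu(\omega)$. If instead $\zeta>\zeta_0$, then $\|K\|\le\|J\|/(\zeta_0\eta)$. $\square$

**Proof of Theorem 2.1:** Let $T,\eta>0$ and let $\omega$ minimize $\mathcal E$. By (2.3), the inequality $S(\omega)\le S(\omega_\Gamma)$ and Proposition 4.1,
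$$\mathcal E(\omega)\ge F_T^{\mathrm{HFB}}-C\|J\|\sqrt{\nu(\omega)}-\frac{C\|J\|^2}\eta+\eta\,\nu(\omega)\ge F_T^{\mathrm{HFB}}-\frac{C'\|J\|^2}\eta.$$
Consequently every state $\omega'$ obeys
$$\omega'(H)-TS(\omega')\ge F_T^{\mathrm{HFB}}-\eta\,\nu(\omega')-\frac{C'\|J\|^2}\eta.$$
Optimizing over $\eta$ proves the theorem for $T>0$. The case $T=0$ follows by letting $T\to0$. $\square$

## 5 Conclusion of the Main Theorems

We first translate back to creation and annihilation operators. We have $c_p=\phi(w_p)/\sqrt2$ with $w_p=(e_{2p-1}+ie_{2p})/\sqrt2$, and the vectors $w_p,\bar w_p$ form an orthonormal basis of $\mathbb C^n$. By (2.2), the diagonal blocks of $\Gamma$ in this basis are $2\gamma_1-1$ and $1-2\gamma_1$, up to transposition. Hence
$$\nu(\omega)=2m-\|\Gamma\|^2\le8\operatorname{tr}\gamma_1^\omega(1-\gamma_1^\omega). \tag{5.1}$$

Let $\mu^\omega$ denote the totally antisymmetric part of the tensor $\omega(\phi_i\phi_j\phi_k\phi_l)$. By the anticommutation relations,
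$$\omega(c_p^*c_q^*c_sc_r)=\tfrac14\,\mu^\omega(\bar w_p,\bar w_q,w_s,w_r)+(\text{an affine function of }\Gamma). \tag{5.2}$$

**Proof of Theorem 1.2:** By (5.2), the Hamiltonian (1.1) has the form (2.1) with $\|J\|\le\frac18\|W\|_{\mathrm{HS}}$. Now apply Theorem 2.1 to a state attaining $F_T$, and use (5.1). $\square$

**Proof of Theorem 1.1:** *Finite dimension.* Let $\mathfrak h=\mathbb C^m$. In this step $\omega$ may be any state on Fock space.

Let $\mathcal C$ be the convex hull of the triples $(\Gamma,\mu,S)$ of all quasi-free states. It is a compact subset of a finite-dimensional real vector space. The set
$$\mathcal D=\mathcal C+\big\{(0,\xi,-s):\ \|\xi\|\le C_0\sqrt{\nu(\omega)},\ s\ge0\big\},$$
where $\xi$ ranges over real antisymmetric 4-tensors, is closed and convex.

Suppose that the triple of $\omega$ does not lie in $\mathcal D$. Then some linear functional takes a value at this triple which is strictly below its infimum over $\mathcal D$. On triples of states, every linear functional has the form $\omega'\mapsto\omega'(H)-TS(\omega')$ with $H$ as in (2.1). Here $T\ge0$, since the infimum over $\mathcal D$ is finite. That infimum equals $F_T^{\mathrm{HFB}}-C_0\|J\|\sqrt{\nu(\omega)}$, which contradicts Theorem 2.1.

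Thus there is a finite mixture of quasi-free states with the same $\Gamma$ as $\omega$, with average entropy at least $S(\omega)$, and with
$$\Big\|\mu^\omega-\sum_jp_j\mu^{\omega_j}\Big\|\le C_0\sqrt{\nu(\omega)}.$$
The affine terms in (5.2) cancel in the difference of the 2-body density matrices, so (5.1) gives the claim.

*Infinite dimension.* Write $\gamma=\gamma_1^\omega$. If $\operatorname{tr}\gamma(1-\gamma)=0$, then $\omega$ is a Slater determinant and there is nothing to prove. Otherwise let $P$ project onto the first $m$ vectors of an eigenbasis of $\gamma$.

Apply the first step to the restriction of $\omega$ to the Fock space over $P\mathfrak h$. Extend each of the resulting states by taking its product with $\omega_\perp$, the quasi-free state over $(1-P)\mathfrak h$ with 1-body density matrix $(1-P)\gamma$ and no pairing. These products $\omega_j$ are quasi-free, and $\sum_jp_j\gamma_1^{\omega_j}=\gamma$.

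The entropy inequality follows from subadditivity of $S$, since $\omega_\perp$ has maximal entropy for its 1-body density matrix. Compared with the finite-dimensional error, $\gamma_2^\omega-\sum_jp_j\gamma_2^{\omega_j}$ contains the additional terms
$$\big(\gamma_2^\omega-(P\otimes P)\gamma_2^\omega(P\otimes P)\big)-(1-\mathrm{Ex})\big(\gamma\otimes\gamma-P\gamma\otimes P\gamma\big).$$
They tend to zero in Hilbert–Schmidt norm as $m\to\infty$. For large $m$ their norm is therefore at most $\sqrt{\operatorname{tr}\gamma(1-\gamma)}$. $\square$

**Proof of Corollary 1.3:** By Wick's rule, a quasi-free state has
$$\gamma_2=(1-\mathrm{Ex})\gamma_1\otimes\gamma_1+|\alpha\rangle\langle\alpha|,$$
where $\alpha_{rs}=\omega(c_sc_r)$ obeys $\|\alpha\|^2\le\operatorname{tr}\gamma_1$ (see [2]). For a projection $\Pi$ of rank $M$, it follows that $\operatorname{tr}\Pi\gamma_2\le2M+\operatorname{tr}\gamma_1$.

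Averaging over the mixture of Theorem 1.1 gives the bound $2M+N$. The error in that theorem contributes at most $C\sqrt N\,\|\Pi\|_{\mathrm{HS}}=C\sqrt{MN}$. $\square$

**Optimality.** On four modes consider
$$H_0=-\big(c_1^*c_2^*c_4c_3+c_3^*c_4^*c_2c_1\big).$$
Its unique ground state is $2^{-1/2}(c_1^*c_2^*+c_3^*c_4^*)\Omega$, where $\Omega$ is the vacuum, and its energy is $-1$. This state is pure and has $\Gamma=0$, so it is not quasi-free. By compactness there is a $\delta>0$ such that all quasi-free states have energy at least $-1+\delta$.

Now take the sum of $N/2$ copies of $H_0$ on disjoint sets of modes. Its ground state has $N$ particles, and $\|W\|_{\mathrm{HS}}=C\sqrt N$. Restrictions of quasi-free states are quasi-free, so
$$F_0^{\mathrm{HFB}}-F_0\ge\frac{\delta N}2=c\sqrt N\,\|W\|_{\mathrm{HS}}.$$
The energy of a state is here $\frac12\operatorname{tr}W\gamma_2$. It follows that the $\gamma_2$ of the ground state has distance at least $c\sqrt N$ from that of every mixture of quasi-free states.

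## 6 The Quasi-Free Approximation Ratio

Let $H$ be traceless and of the form (2.1), and let $g$ be the maximum of $|\omega(H)|$ over quasi-free states. Theorem 2.1, applied to $\pm H$ with $T=0$ and $\nu\le n$, shows that
$$\|H\|_{\mathrm{Op}}\le g+C_0\sqrt n\,\|J\|.$$
Theorem 1.4 is thus a consequence of the following bound.

**Proposition 6.1.** *We have $\|J\|\le19g$.*

The proof uses the non-commutative Grothendieck inequality in Haagerup's form [24]. It states that for every bounded bilinear form $b$ on a $C^*$-algebra there are states $\varphi_1,\dots,\varphi_4$ such that
$$|b(A,B)|\le\|b\|\,\big(\varphi_1(A^*A)+\varphi_2(AA^*)\big)^{1/2}\big(\varphi_3(B^*B)+\varphi_4(BB^*)\big)^{1/2}.$$

**Proof:** Since $H$ is traceless, (2.3) gives
$$\omega_\Gamma(H)+\omega_{-\Gamma}(H)=6J(\Gamma,\Gamma).$$
Taking $\Gamma=iA$, we see that $|J(A,A)|\le g/3$ for every real antisymmetric contraction $A$. By polarization, $|J(A,B)|\le2g/3$ for any two such matrices.

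The form $J$ depends only on the antisymmetric parts of its arguments. Splitting these into real and imaginary parts shows that $J$ has norm at most $8g/3$ as a bilinear form on the $C^*$-algebra of $n\times n$ matrices.

Let $y$ be the real part of the sum of the four density matrices given by Haagerup's inequality. Then $y\ge0$ and $\operatorname{tr}y=4$. For real antisymmetric $A$ and $B$ we obtain
$$|J(A,B)|\le\frac{8g}3\,\big(\operatorname{tr}yA^TA\big)^{1/2}\big(\operatorname{tr}yB^TB\big)^{1/2}.$$
After an orthogonal change of basis, $y$ is diagonal with entries $y_1\ge\dots\ge y_n$.

Fix $i<j$. Let $A=e_ie_j^T-e_je_i^T$, and let $B^{ij}$ have the entries $J_{ijkl}$ for $k,l>j$ and zero otherwise. Then
$$J(A,B^{ij})=2\|B^{ij}\|^2,\qquad \operatorname{tr}yA^TA\le2y_i,\qquad \operatorname{tr}y(B^{ij})^TB^{ij}\le y_j\|B^{ij}\|^2.$$
It follows that $\|B^{ij}\|^2\le\frac{32}9g^2y_iy_j$. By total antisymmetry of $J$, and since $\sum_{i<j}y_iy_j\le8$,
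$$\|J\|^2=12\sum_{i<j}\|B^{ij}\|^2\le12\cdot\frac{32}9\cdot8\,g^2\le(19g)^2.\qquad\square$$
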